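\documentclass[10pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\liel}{\mathfrak{l}}
\newcommand{\liei}{\mathfrak{i}}
\newcommand{\liea}{\mathfrak{a}}
\newcommand{\liek}{\mathfrak{k}}
\newcommand{\lier}{\mathfrak{r}}
\newcommand{\lien}{\mathfrak{n}}
\newcommand{\lieu}{\mathfrak{u}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Is}{Is}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
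\DeclareMathOperator{\tr}{tr}

\title[Rigid structures with hyperbolic automorphisms]{Rigid geometric structures with hyperbolic automorphisms are locally homogeneous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth rigid geometric structure of algebraic type, containing a connection or a volume, is locally homogeneous \emph{everywhere} if its automorphisms have hyperbolic dynamics. Thus Gromov's open dense orbit is the whole manifold for transitive Anosov diffeomorphisms, volume-preserving Anosov flows, and nonuniformly hyperbolic volume-preserving systems. No regularity of the stable and unstable bundles is assumed. We deduce that a transitive Anosov diffeomorphism preserving such a structure is smoothly conjugate to an affine map of an infranilmanifold, provided the fundamental group has no nonabelian free subgroup. On closed manifolds with an invariant volume, we also prove local homogeneity for ergodic actions with reductive isotropy, and for analytic structures whose Killing algebra is semisimple and has an open orbit.
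\end{abstract}

\maketitle

\section{Introduction}

A geometric structure on a connected manifold $M$ is \emph{locally homogeneous} when its local Killing fields span every tangent space. We call it \emph{quasihomogeneous} when they do so over a dense open set, but not over all of $M$. The structures considered here are Gromov's rigid structures of algebraic type, or \emph{rigid A-structures}. The main examples are pseudo-Riemannian metrics and linear connections, possibly accompanied by tensor fields.

Quasihomogeneity has mostly been studied in low dimension. Dumitrescu and Guillot classified the quasihomogeneous analytic torsion-free connections on surfaces, and found some on compact surfaces~\cite{DuG}. Dumitrescu proved that \emph{an analytic Lorentz metric on a closed $3$-manifold is never quasihomogeneous}~\cite{Du}. Germs of such metrics are the subject of the article of Dumitrescu and Melnick~\cite{DM}, which is our starting point; see Subsection~\ref{example} concerning its main statement. In higher dimension, Melnick excluded quasihomogeneity for closed analytic Lorentz manifolds which are aspherical, complete, and have semisimple Killing algebra~\cite{Me}.

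The interest of the problem comes from Gromov's theorem: \emph{a rigid A-structure whose automorphism group has a dense orbit is locally homogeneous on a dense open set}~\cite{Gr}. To use this in the classification of dynamical systems, one needs to know that the open set is all of $M$. This issue is raised in~\cite[7.3.C]{DG}, \cite{BF} and~\cite[Question 1.2]{Fr}. Frances settled it for smooth closed Lorentz $3$-manifolds~\cite{Fr}. For Anosov systems it was settled, in the course of their classification, by Benoist, Foulon and Labourie for contact flows~\cite{BFL}, and by Benoist and Labourie for connection-preserving diffeomorphisms~\cite{BL}. Both works assume that the stable and unstable bundles are $C^\infty$, and make these bundles part of the geometric structure.

We prove that hyperbolicity alone is enough, even if it is not uniform. A \emph{hyperbolic measure} of a diffeomorphism is a compactly supported invariant probability measure whose Lyapunov exponents are almost everywhere nonzero. A hyperbolic periodic orbit carries such a measure. Smooth means $C^\infty$, and a \emph{volume} is a smooth positive density.

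\begin{theorem}\label{main}
Let $\phi$ be a smooth rigid A-structure on a connected manifold $M$, containing a linear connection or a volume. Suppose that each nonempty open subset of $M$ has positive mass for some hyperbolic measure of some automorphism of $\phi$. Then $\phi$ is locally homogeneous on all of $M$.
\end{theorem}

If $\phi$ is already known to have an open dense orbit, a single hyperbolic periodic point in this orbit suffices. There is also a version for flows.

\begin{corollary}\label{cor}
A smooth rigid A-structure $\phi$ on a closed connected manifold is locally homogeneous in each of the following cases.
\begin{enumerate}[(i)]
\item It contains a linear connection and is preserved by a transitive Anosov diffeomorphism.
\item It is preserved by a volume-preserving diffeomorphism with nonzero Lyapunov exponents almost everywhere.
\item It is preserved by a volume-preserving action of $\RR^k$, and for some element of the action, the Oseledets space of exponent zero is almost everywhere the tangent space to the orbit. This includes all volume-preserving Anosov flows.
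\end{enumerate}
\end{corollary}

Benoist and Labourie proved that \emph{a transitive Anosov diffeomorphism which preserves a connection and has $C^\infty$ stable and unstable bundles is smoothly conjugate to an affine map of an infranilmanifold}~\cite{BL}. One expects the hypothesis on the bundles to be superfluous. Feres obtained this for volume-preserving maps under a pinching condition~\cite{Fe1}, and flat connections are the subject of~\cite{Ts}. Theorem~\ref{main} lets us remove the hypothesis on every manifold known to carry an Anosov diffeomorphism.

\begin{theorem}\label{classification}
Let $f$ be a diffeomorphism of a closed connected manifold $M$, preserving a smooth rigid A-structure which contains a linear connection or a volume. Assume one of the following.
\begin{enumerate}[(i)]
\item $f$ is a transitive Anosov diffeomorphism, and $\pi_1(M)$ has no nonabelian free subgroup.
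\item The supports of the hyperbolic measures of $f$ have dense union, and $\pi_1(M)$ is virtually nilpotent.
\end{enumerate}
Then $f$ is smoothly conjugate to an affine Anosov diffeomorphism of an infranilmanifold.
\end{theorem}

On tori and infranilmanifolds, Anosov diffeomorphisms are automatically transitive~\cite{Ma}. Hence \emph{an Anosov diffeomorphism of a torus is smoothly conjugate to an affine one if and only if it preserves a smooth connection}. In case (ii), uniform hyperbolicity is part of the conclusion. In contrast, every closed manifold of dimension at least two carries a volume-preserving diffeomorphism with nonzero exponents~\cite{DP}.

Our method also gives two results in which no hyperbolicity is assumed.

\begin{theorem}\label{reductive}
Let $\phi$ be a smooth rigid A-structure containing a volume, on a closed connected manifold. Then $\phi$ is locally homogeneous in each of the following cases.
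\begin{enumerate}[(i)]
\item The automorphism group of $\phi$ is ergodic, and the local isotropy group at a point of the open orbit is reductive.
\item The manifold and $\phi$ are real analytic, and the Killing algebra is semisimple and has an open orbit.
\end{enumerate}
\end{theorem}

Point (ii) extends Melnick's result to all rigid A-structures containing a volume, and removes from it both asphericity and completeness.

Two ideas come from~\cite{Du,DM}: to evaluate the volume form on Killing fields, and to use the Kostant--Rosenlicht theorem on closed orbits. In those articles and in~\cite{Fr}, the closed orbits are orbits of jets of the structure under the structure group of a frame bundle. We use instead the adjoint group of the Killing algebra $\lieg$. The volume form defines a vector in $\Lambda^n\lieg^*$, where $n=\dim M$. This vector moves along an orbit while $\lieg$ is transitive, and tends to zero at the boundary of the homogeneous set. Hyperbolicity forces its stabilizer to contain a maximal torus. The orbit is then closed, and so there is no boundary.

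The article is organized as follows. Section~\ref{section2} contains a criterion for local homogeneity and the lemma on closed orbits. Theorem~\ref{main} and Corollary~\ref{cor} are proved in Section~\ref{section3}, Theorem~\ref{classification} in Section~\ref{section4}, and Theorem~\ref{reductive} in Section~\ref{section5}.

We do not know whether the hypotheses on $\pi_1(M)$ in Theorem~\ref{classification} are needed. Nor do we settle the problem of the open dense orbit for arbitrary dynamics:

\begin{question}
Let $\phi$ be a rigid A-structure containing a volume, on a closed manifold. If its automorphism group has a dense orbit, must $\phi$ be locally homogeneous?
\end{question}

In a counterexample, no hyperbolic measure of any automorphism could give positive mass to the open orbit.

\section{Killing Lie Algebra. Closed Orbits}\label{section2}

Let $M$ be a connected manifold of dimension $n\geq 1$. Denote by $F^kM$ its bundle of frames of order $k$, whose structure group $D^k$ is a real algebraic group. An \emph{A-structure} $\phi$ of order $r$ is a smooth equivariant map from $F^rM$ to a smooth real algebraic variety on which $D^r$ acts algebraically. For $k\geq r$, its prolongation is a map $\phi^k$ of the same kind, defined on $F^kM$.

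Two points of $M$ are \emph{$k$-equivalent} if $\phi^k$ sends their fibers to the same $D^k$-orbit. The stabilizer of a value of $\phi^k$ over $x$ is the algebraic group $\Is^k(x)$ of isometric $k$-jets fixing $x$. The structure is \emph{rigid} if there is $k_0$ such that $\Is^{k+1}(x)\to\Is^k(x)$ is injective for all $x$ and all $k\geq k_0$. Adding tensor fields to a rigid A-structure gives a rigid A-structure.

We write $\lieg_x$ for the finite-dimensional Lie algebra of germs of Killing fields at $x$, and $\liei_x$ for the subalgebra of those vanishing at $x$. The \emph{local isotropy group} $I_x$ consists of the germs of local isometries fixing $x$. For a subalgebra $\liel\subset\lieg_x$, the space of values at $x$ is denoted $\liel(x)$, and $\liel$ is \emph{transitive at $x$} if $\liel(x)=T_xM$. Let $\Omega$ be the open set of points $x$ at which $\lieg_x$ is transitive. Any two points in a component of $\Omega$ are related by a local isometry. Consequently, Killing fields can be continued along all paths in $\Omega$.

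We use the following theorems of Gromov, the second of which generalizes Singer's theorem~\cite{Si}. See~\cite[\S 1.6 and \S 3]{Gr}, and the accounts in~\cite{DG,Be,Fe2}.

\begin{theorem}[Gromov]\label{gromov}
Let $\phi$ be a smooth rigid A-structure.
\begin{enumerate}[(i)]
\item There is a dense open set $M_{\rm reg}$, invariant by local isometries, whose points $x$ have the following properties. The orbits of $\lieg_x$ near $x$ have constant dimension. The orbit of $x$ under all local isometries is, near $x$, an embedded submanifold with tangent space $\lieg_x(x)$. For large $k$, taking $k$-jets identifies $I_x$ with $\Is^k(x)$, and the Lie algebra of this group is $\liei_x$.
\item If all points of a connected open set are $k$-equivalent for every large $k$, then this set is contained in $\Omega$.
\end{enumerate}
\end{theorem}

Note that $\Omega\subset M_{\rm reg}$, since each component of $\Omega$ meets $M_{\rm reg}$.

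From now on, \emph{$\phi$ is a smooth rigid A-structure containing a linear connection or a volume}. In either case, its local isometries preserve a connection $\nabla$ on the line bundle $\Lambda^nT^*M$. Define the divergence of a vector field $Z$ by
$$L_Z\nu=\nabla_Z\nu+(\dv Z)\,\nu \qquad\mbox{for all $n$-forms }\nu.$$
When $\phi$ contains a volume, we take $\nabla$ to be the connection for which this volume is parallel. Then $\dv$ is the usual divergence, and it vanishes on Killing fields.

\subsection{Killing fields along a path}

In the smooth category, Killing fields need not extend across the boundary of $\Omega$. Their jets, however, have limits along paths.

\begin{definition}
An \emph{admissible pair} $(c,\liel)$ consists of a smooth path $c:[0,1]\to M$ and a subalgebra $\liel\subset\lieg_{c(0)}$ which can be continued along $c|_{[0,1)}$ and is transitive at $c(t)$ for every $t<1$.
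\end{definition}

\begin{lemma}\label{jets}
Let $(c,\liel)$ be admissible. For $Z\in\liel$ and any $k$, the $k$-jet of $Z$ at $c(t)$ extends to a smooth function of $t\in[0,1]$.
\end{lemma}

\begin{proof}
We may assume $k\geq k_0$. The lift of a Killing field to $F^{k+1}M$ annihilates $d\phi^{k+1}$. In a chart around $c(1)$, this is a system of linear equations on its $(k+1)$-jet, with smooth coefficients. A solution at $x$ with zero $k$-jet is tangent to the kernel of $\Is^{k+1}(x)\to\Is^k(x)$, so it is zero. The matrix multiplying the derivatives of order $k+1$ is thus injective at every point, and has a smooth left inverse. This expresses the derivatives of order $k+1$ of any Killing field linearly in terms of its $k$-jet, with coefficients that are smooth in the whole chart. Hence the $k$-jet of $Z$ at $c(t)$ solves a linear differential equation whose coefficients are smooth up to $t=1$.
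\end{proof}

Choose a nonzero parallel $n$-form $\nu_t$ along $c$. Define $\sigma_t\in\Lambda^n\liel^*$ and $m_t\in\liel^*$ by
$$\sigma_t(Z_1,\dots,Z_n)=\nu_t\big(Z_1(c(t)),\dots,Z_n(c(t))\big),\qquad m_t(Z)=(\dv Z)(c(t)).$$
By Lemma~\ref{jets}, both extend smoothly to $[0,1]$. We have $\sigma_t\neq0$ for $t<1$, and $\sigma_1\neq 0$ if and only if the limit values of $\liel$ span $T_{c(1)}M$. When $\dim\liel=n=3$, the form $\sigma$ is the function $\vol(K_1,K_2,K_3)$ of~\cite{Du,DM}.

We denote by a dot the representations of $\liel$ on $\liel^*$ and $\Lambda^n\liel^*$ induced by $\ad$. For $t<1$, choose $\xi_t\in\liel$, depending smoothly on $t$, with $\xi_t(c(t))=\dot c(t)$.

\begin{lemma}\label{equations}
For $t<1$,
\begin{equation}\label{ode}
\dot m_t=-\xi_t\cdot m_t,\qquad \dot\sigma_t=-\xi_t\cdot\sigma_t+m_t(\xi_t)\,\sigma_t.
\end{equation}
Moreover, every $\xi\in\liel$ vanishing at $c(0)$ satisfies
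\begin{equation}\label{fixed}
\xi\cdot m_0=0,\qquad \xi\cdot\sigma_0=m_0(\xi)\,\sigma_0.
\end{equation}
\end{lemma}

\begin{proof}
A Killing field $\xi$ preserves $\nabla$, so $\xi(\dv Z)=\dv[\xi,Z]$. At a point where $\nabla\nu=0$, we also have
$$\xi\big(\nu(Z_1,\dots,Z_n)\big)=(\dv\xi)\,\nu(Z_1,\dots,Z_n)+\sum_i\nu(Z_1,\dots,[\xi,Z_i],\dots,Z_n).$$
Taking $\xi=\xi_t$ at $c(t)$ gives (\ref{ode}). At a zero of $\xi$ both left sides vanish, which gives (\ref{fixed}).
\end{proof}

\begin{proposition}\label{criterion}
Suppose that $\Omega$ is dense. Suppose also that $\sigma_1\neq0$ for every pair $(c,\lieg_{c(0)})$ with $c([0,1))\subset\Omega$. Then $\Omega=M$.
\end{proposition}

\begin{proof}
We first show that the endpoints of such a path are $k$-equivalent for all $k\geq r$. Since $\sigma_1\neq 0$, we can choose $\xi_t$ smooth on $[0,1]$. The lifts of the fields $\xi_t$ to $F^kM$ define a principal connection on $c^*F^kM$, which is smooth on $[0,1]$ by Lemma~\ref{jets}. Along a parallel section, $\phi^k$ is constant for $t<1$, hence for $t\leq 1$. The claim follows.

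Assume now that $S=M\setminus\Omega$ is not empty. The function $e_k(x)=\dim\Is^k(x)$ is upper semicontinuous in $x$, and nonincreasing in $k\geq k_0$. Let $e=\lim_k e_k$, and choose $s\in S$ where $e|_S$ is minimal. Choose $k_1\geq k_0$ with $e_{k_1}(s)=e(s)$, and a coordinate ball $B$ around $s$ on which $e_{k_1}\leq e(s)$.

For $x\in B\cap\Omega$, let $s'$ be the first point of $S$ on the segment from $x$ to $s$. By the first paragraph, $e(x)=e(s')\geq e(s)$. The inequality $e\geq e(s)$ also holds on $B\cap S$. Therefore $e_k\equiv e(s)$ on $B$, for every $k\geq k_1$.

Fix $k\geq k_1$. All the $D^k$-orbits met by $\phi^k(F^kB)$ have the same dimension $d$. Over $B\cap\Omega$ the rank of $\phi^k$ is $d$, so by density it is at most $d$ over $B$. Its rank along each fiber is exactly $d$. Thus $\phi^k$ has constant rank on $F^kB$, and its level sets project submersively to $B$. The $k$-equivalence classes in $B$ are therefore open, and there is only one. Theorem~\ref{gromov}~(ii) gives $B\subset\Omega$, a contradiction.
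\end{proof}

\subsection{Closed orbits}

In an affine variety, an orbit is closed if the stabilizer contains a maximal torus; see Steinberg~\cite[\S 2.13]{St}. We need a variant for real Lie algebras which are not assumed algebraic. For the facts on algebraic groups used in this article, see~\cite{Bo}.

\begin{lemma}\label{closed}
Let a real Lie algebra $\liel$ act linearly on a finite-dimensional real vector space $V$, and let $G\subset GL(V)$ be the corresponding connected group. Let $v\in V$ have annihilator $\liel_v$. If some $A\in\liel_v$ acts invertibly on $\liel/\liel_v$, then $Gv$ is a closed embedded submanifold of $V$.
\end{lemma}

\begin{proof}
We may replace $\liel$ by its image in $\mathfrak{gl}(V)$. Let $\mathbf G$ be the Zariski closure of $G$ in $GL(V_\CC)$, with Lie algebra $\hat\liel$. By Chevalley's theorem, $[\hat\liel,\hat\liel]=[\liel,\liel]_\CC$. The hypothesis gives $\liel=\liel_v+[A,\liel]$. So the algebraic subgroup $\mathbf G_v[\mathbf G,\mathbf G]$ contains $G$, and equals $\mathbf G$. It follows that
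$$\hat\liel=\hat\liel_v+\liel_\CC,\qquad \hat\liel/\hat\liel_v=(\liel/\liel_v)_\CC.$$

The semisimple part $A_s$ of $A$ lies in $\hat\liel_v$ and acts invertibly on $\hat\liel/\hat\liel_v$. Its centralizer in $\hat\liel$ is thus contained in $\hat\liel_v$. Now $A_s$ is tangent to a maximal torus $\mathbf T$ of $\mathbf G$, and this torus must fix $v$. Let $\mathbf B=\mathbf U\mathbf T$ be a Borel subgroup, with $\mathbf U$ unipotent. The orbit $\mathbf Bv=\mathbf Uv$ is Zariski closed by the Kostant--Rosenlicht theorem~\cite{Ro}. As $\mathbf G/\mathbf B$ is complete, $\mathbf Gv$ is Zariski closed as well.

The smooth variety $\mathbf Gv$ is defined over $\RR$, so $\mathbf Gv\cap V$ is a closed submanifold of $V$, of real dimension $\dim_\CC\mathbf Gv$. Since $\liel_\CC$ is an ideal of $\hat\liel$, the equality $\liel_\CC w=\hat\liel w$, true for $w=v$, holds for all $w\in\mathbf Gv$. The orbits of $G$ in $\mathbf Gv\cap V$ are therefore open. They are its connected components.
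\end{proof}

\section{No quasihomogeneous structures with hyperbolic automorphisms}\label{section3}

\subsection{Nondegenerate isotropy}

\begin{definition}\label{nondeg}
A subalgebra $\liel\subset\lieg_x$ has \emph{nondegenerate isotropy} at $x$ if there are a central subalgebra $\liea\subset\liel$ of divergence-free fields, and a field $A\in\liel\cap\liei_x$ whose linear part is invertible on $T_xM/\liea(x)$.
\end{definition}

The subalgebra $\liea$ is only needed for flows. For diffeomorphisms it will be zero.

\begin{lemma}\label{open}
If $\liel$ has nondegenerate isotropy at $x$, and its orbits near $x$ have constant dimension, then $\liel$ is transitive at $x$.
\end{lemma}

\begin{proof}
The orbits form a foliation to which $A$ is tangent. So the linear part of $A$ is zero on $T_xM/\liel(x)$. It is also invertible on this space, which must then be zero.
\end{proof}

The next proposition is the main step. If $\phi$ contains a volume, then $m_t=0$, and the proof reduces to one application of Lemma~\ref{closed} to $\sigma_0$. In general, the last term of (\ref{ode}) rescales $\sigma_t$, and we control it by applying the lemma first to $m_0$.

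\begin{proposition}\label{key}
Let $(c,\liel)$ be admissible. If $\liel$ has nondegenerate isotropy at $c(0)$, then $\sigma_1\neq0$.
\end{proposition}

\begin{proof}
Put $x=c(0)$ and $\mathfrak j=(\liel\cap\liei_x)+\liea$. Then $A$ acts invertibly on $\liel/\mathfrak j\cong T_xM/\liea(x)$. The relations (\ref{fixed}) hold for all $\xi\in\mathfrak j$, because for $\xi\in\liea$ every term in them vanishes.

Let $L$ be the simply connected group with Lie algebra $\liel$, and let $\liek$ be the annihilator of $m_0$ in $\liel$. Since $\liek\supset\mathfrak j$, Lemma~\ref{closed} shows that the coadjoint orbit $Lm_0$ is a closed submanifold of $\liel^*$. By (\ref{ode}), it contains $m_t$ for $t<1$, and so for $t\leq1$. We can therefore write
$$m_t=b_t\cdot m_0,\qquad t\in[0,1],$$
for a smooth path $b_t$ in $L$ starting at the identity. Set
$$\eta_t=b_t^{-1}\dot b_t,\qquad \zeta_t=\Ad(b_t^{-1})\xi_t+\eta_t .$$
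Here $\eta_t$ is smooth on $[0,1]$, while $\zeta_t$ is only defined for $t<1$. The first equation of (\ref{ode}) says that $\zeta_t\in\liek$.

The restriction of $m_0$ to $\liek$ vanishes on $[\liek,\liek]$. Hence
$$\pi(\zeta)\tau=\zeta\cdot\tau-m_0(\zeta)\,\tau$$
defines a representation of $\liek$ on $\Lambda^n\liel^*$. The annihilator of $\sigma_0$ for $\pi$ contains $\mathfrak j$, and $A$ is invertible on $\liek/\mathfrak j$. By Lemma~\ref{closed}, the orbit $\mathcal O$ of $\sigma_0$ for this representation is closed. It does not contain $0$.

Consider the path
$$\tau_t=\exp\Big(\int_0^t m_0(\eta_u)\,du\Big)\; b_t^{-1}\cdot\sigma_t,$$
which is smooth on $[0,1]$. We have $m_t(\xi_t)=m_0(\zeta_t)-m_0(\eta_t)$. The second equation of (\ref{ode}) thus becomes
$$\dot\tau_t=-\zeta_t\cdot\tau_t+m_0(\zeta_t)\,\tau_t=-\pi(\zeta_t)\tau_t .$$
So $\tau_t\in\mathcal O$ for $t<1$. As $\mathcal O$ is closed, $\tau_1\neq0$, and therefore $\sigma_1\neq0$.
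\end{proof}

We obtain a statement which involves neither compactness nor global automorphisms.

\begin{proposition}\label{local}
If the points $x\in M_{\rm reg}$ at which $\lieg_x$ has nondegenerate isotropy are dense in $M$, then $\phi$ is locally homogeneous.
\end{proposition}

\begin{proof}
By Lemma~\ref{open} these points lie in $\Omega$, so $\Omega$ is dense. Each component of $\Omega$ contains one of them, so the isotropy is nondegenerate at every point of $\Omega$. Now apply Propositions~\ref{key} and~\ref{criterion}.
\end{proof}

\subsection{Hyperbolic measures}

Let $\liea$ be an abelian Lie algebra, possibly zero, of divergence-free Killing fields defined on all of $M$. Add a basis of $\liea$ to the structure $\phi$. Then $\liea$ is central in every $\lieg_x$. Let $f$ be an automorphism of the enlarged structure, and $\mu$ a compactly supported invariant probability measure. Assume that for $\mu$-almost every $x$, the Oseledets space of exponent zero is $\liea(x)$.

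The use of recurrence to produce local isotropy goes back to Gromov~\cite{Gr}; compare~\cite[Section 5]{Fr}.

\begin{lemma}\label{recurrence}
For $\mu$-almost every $x\in M_{\rm reg}$, the algebra $\lieg_x$ has nondegenerate isotropy at $x$.
\end{lemma}

\begin{proof}
Write $T_xM=E^s_x\oplus\liea(x)\oplus E^u_x$ according to the sign of the exponents. By the theorems of Lusin and Poincar\'e, for almost every $x$ there are $n_j\to+\infty$ such that $f^{n_j}(x)\to x$, and the splitting at $f^{n_j}(x)$ converges to the splitting at $x$. Let $x\in M_{\rm reg}$ be such a point. By Theorem~\ref{gromov}~(i), there are time-one maps $g_j$ of Killing fields tending to zero, such that $h_j=g_j\circ f^{n_j}$ fixes $x$.

On $T_xM/\liea(x)\cong E^s_x\oplus E^u_x$, the differential of $h_j$ can be written $P_j\circ(S_j\oplus U_j)$, where
$$P_j\to \mathrm{Id},\qquad \|S_j\|\to0,\qquad\|U_j^{-1}\|\to0.$$
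For large $j$ it has no eigenvalue of modulus one. Otherwise there are, for infinitely many $j$, complex unit vectors $w_j=(w_j^s,w_j^u)$ and numbers $|z_j|=1$ with
$$(S_jw_j^s,\,U_jw_j^u)=z_jP_j^{-1}w_j.$$
The first component gives $w_j^s\to0$ and the second gives $w_j^u\to 0$, which is absurd.

Fix a large $j$. The Zariski closure of the group generated by $h_j$ in $I_x$ is an abelian Lie group with finitely many components. So a positive power of $h_j$ is the exponential of some $A\in\liei_x$. This $A$ is invertible on $T_xM/\liea(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\liea=0$. By Lemma~\ref{recurrence}, every nonempty open subset of $M_{\rm reg}$ contains a point with nondegenerate isotropy. Proposition~\ref{local} concludes.
\end{proof}

If the local isometries have an open dense orbit, it is enough that one hyperbolic measure give this orbit positive mass. Indeed, the isotropy is then nondegenerate at one point of the orbit, and so at all of them.

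\begin{proof}[Proof of Corollary~\ref{cor}]
In case (i), hyperbolic periodic points are dense. In cases (ii) and (iii), add the invariant volume to $\phi$, and let $\mu$ be this volume, normalized. In case (iii), let $\liea$ be spanned by the generators of the action. Lemma~\ref{recurrence} and Proposition~\ref{local} show that the enlarged structure is locally homogeneous, and so is $\phi$.
\end{proof}

\subsection{An example with degenerate isotropy}\label{example}

Density of $\Omega$ alone does not imply local homogeneity, even for analytic Lorentz metrics in dimension three. On the group $SL(2,\RR)$ of matrices $\left(\begin{smallmatrix}p&q\\ r&s\end{smallmatrix}\right)$, consider
$$g_0=dq\,dr-dp\,ds,\qquad\theta=p\,dr-r\,dp,\qquad g=g_0+r^3\theta^2 .$$
The metric $g_0$ is bi-invariant and $\theta$ is a left-invariant isotropic form, so $g$ is a Lorentz metric. Let $b_1,b_2$ be upper triangular, with upper left entries $t,u>0$. The map $X\mapsto b_1Xb_2$ multiplies $r$ by $u/t$ and $\theta$ by $u^2$. It preserves $g$ when $t^3=u^7$, and these maps act transitively on each of the sets $\{r>0\}$ and $\{r<0\}$. In the coordinates $x=p/r$, $y=s/r$, $z=1/r$,
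$$g=z^{-2}\big(dz^2-dx\,dy+H\,dx^2\big),\qquad H=z^{-5}.$$
This is a Schr\"odinger-type metric (compare~\cite{BHR}), and
$$\mathrm{Ric}+2g=-\tfrac12\big(H''-H'/z\big)\,dx^2=-\tfrac{35}{2}\,r^3\theta^2 .$$
This tensor vanishes exactly on $\{r=0\}$. Thus $g$ is quasihomogeneous.

The example shows that~\cite[Theorem 1]{DM} does not hold as stated. In the case of unipotent isotropy, its proof uses that a left-invariant Lorentz metric on a nonunimodular three-dimensional group, with a triple nonzero Ricci eigenvalue, has constant curvature. The metric $g$ on $\{r>0\}$ is an exception. We use no result of~\cite{DM}.

\section{Classification of hyperbolic automorphisms}\label{section4}

In this section $f$ and $\phi$ are as in Theorem~\ref{classification}. The hyperbolic periodic points of $f$ are dense; in case (ii) this follows from Katok's closing lemma~\cite{Ka}. By Section~\ref{section3}, the structure is locally homogeneous, and its isotropy is nondegenerate with $\liea=0$. All local Killing fields therefore extend to the universal cover $\widetilde M$, where they form a transitive Lie algebra $\lieg$.

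Let $\Gamma$ be the deck group, and let $\Lambda$ be the group of all lifts of powers of $f$. Then $[\Lambda,\Lambda]\subset\Gamma$. Every germ $h$ of local isometry of $\widetilde M$ induces an automorphism $\rho(h)$ of $\lieg$. In particular, we get a representation $\rho:\Lambda\to\Aut(\lieg)$.

\subsection{The monodromy is transitive}

Each $\liei_x$ contains an element which is invertible on $\lieg/\liei_x$. So $\liei_x$ is its own normalizer, and $\lieg=\liei_x+[\lieg,\lieg]$. A central element of $\lieg$ lies in every $\liei_x$ and is thus zero. We identify $\lieg$ with $\ad\lieg$.

The map $D(x)=\liei_x$, from $\widetilde M$ to a Grassmannian of $\lieg$, is equivariant for $\Lambda$ and for the local flows of $\lieg$. It is an immersion, because $\liei_x$ is its own normalizer. Let $R$ be the Zariski closure of $\rho(\Lambda)$ in $\Aut(\lieg)$, let $R^0$ be its identity component as a Lie group, and let $\lier$ be its Lie algebra.

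\begin{lemma}\label{monodromy}
We have $\lier\subset\lieg$, and $\lien=[\lier,\lier]$ is transitive at every point of $\widetilde M$.
\end{lemma}

\begin{proof}
Fix $x\in\widetilde M$. An element of $\Lambda$, composed with suitable flows of Killing fields, gives a germ fixing $x$. So $\rho(\Lambda)\subset\Int(\lieg)\,\rho(I_x)$. The representation of $I_x$ on $\lieg$ is algebraic, since it is given by the action on jets of vector fields. The Lie algebra $[\lieg,\lieg]$ is algebraic and normalized by $\rho(I_x)$. Hence $\Int(\lieg)\,\rho(I_x)$ lies in an algebraic group with Lie algebra $[\lieg,\lieg]+\liei_x=\lieg$. This proves $\lier\subset\lieg$.

In the open set where $\dim\lier(x)$ is maximal, choose a lift $p$ of a hyperbolic periodic point. Some $\lambda\in\Lambda$ has $p$ as a hyperbolic fixed point. A positive power of $\rho(\lambda)$ equals $\exp A$, with $A$ tangent to the Zariski closure of the group generated by $\rho(\lambda)$. Then $A$ belongs to $\lier$ and normalizes $\liei_p$, so $A\in\lier\cap\liei_p$. It is invertible on $\lieg/\liei_p=T_p\widetilde M$. Thus $\lier$ has nondegenerate isotropy at $p$, and it is transitive at $p$ by Lemma~\ref{open}.

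By Proposition~\ref{key}, a path starting at $p$ has no first point at which $\lier$ fails to be transitive. So $\lier$ is transitive everywhere. Finally, $\lien\supset[A,\lier]$ is transitive at $p$. As $\lien$ is an ideal of $\lier$, its orbits have constant dimension, and it is transitive everywhere.
\end{proof}

Let $\lier_\Gamma$ be the Lie algebra of the Zariski closure of $\rho(\Gamma)$. It contains $\lien$. In both cases of Theorem~\ref{classification}, the group $\rho(\Gamma)$ is virtually solvable, by the Tits alternative~\cite{Ti}. Hence $\lier$ is solvable, and $N=[R^0,R^0]$ is a connected unipotent group with Lie algebra $\lien$.

By Lemma~\ref{monodromy}, $D$ is a local diffeomorphism from $\widetilde M$ to a single $N$-orbit $X$. The $R^0$-orbit containing $X$ is connected and has dimension $n$, and all its $N$-orbits are open. So it equals $X$. The group $\rho(\Lambda)$ normalizes $N$, and thus also preserves $X$.

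\subsection{Completeness}

\begin{proposition}\label{complete}
The map $D:\widetilde M\to X$ is a diffeomorphism.
\end{proposition}

\begin{proof}
Let $\Lambda_0=\Lambda\cap\rho^{-1}(R^0)$ and $\Gamma_0=\Gamma\cap\Lambda_0$. These subgroups have finite index, so $M_0=\Gamma_0\backslash\widetilde M$ is closed.

A composition series of the $R^0$-module $\lien$ gives connected normal subgroups
$$N=N_0\supset N_1\supset\dots\supset N_q=\{1\}.$$
By Lie's theorem, $V_j=N_j/N_{j+1}$ is a vector space of dimension one or two, central in $N/N_{j+1}$, on which $R^0$ acts by similarities. The stabilizers for the action of $N$ on $X$ are algebraic, hence connected, and $X_j=N_j\backslash X$ is a manifold. The group $V_j$ acts on $X_{j+1}$ with quotient $X_j$. Since it is central, all points have the same stabilizer, which is an $R^0$-invariant subspace of $V_j$. So this action is either trivial or free.

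Let $D_j:\widetilde M\to X_j$ be the submersion induced by $D$. We prove by induction that \emph{$D_j$ is surjective with connected fibers}. This is clear for $j=0$, and for $j=q$ it is the proposition. Assume it for $j$. We may suppose that $V_j$ acts freely.

Each $v\in V_j$ generates a vector field on $X_{j+1}$. This field defines a section $\bar v$ of the bundle
$$Q=\ker dD_j/\ker dD_{j+1}$$
over $\widetilde M$, and these sections give a $\Lambda_0$-equivariant identification $Q=\widetilde M\times V_j$. If $B$ is a smooth complement of $\ker dD_{j+1}$ in $\ker dD_j$, let $v^B$ be the section of $B$ representing $\bar v$. Its flow covers the translation flow of $v$ on $X_{j+1}$. We claim:

\smallskip
\noindent$(*)$ \emph{For all compact sets $K\subset\widetilde M$ and $C\subset V_j$, there is a complement $B$ such that, for $x\in K$ and $v\in C$, the trajectory of $v^B$ from $x$ is defined up to time one.}
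\smallskip

Fix a $\Gamma_0$-invariant complement $B_0$, and a $\Gamma_0$-invariant norm on $Q$.

In case (ii), the algebra $\lier_\Gamma$ is nilpotent and contains $\lien$. It acts on $V_j$ by nilpotent infinitesimal similarities, that is, trivially. So a finite index subgroup of $\Gamma_0$ preserves each $v^{B_0}$. These fields descend to a closed manifold and are complete, which proves $(*)$.

In case (i), choose $\lambda\in\Lambda_0$ lifting a positive power of $f$. It induces an Anosov diffeomorphism of $M_0$ with dense periodic points. Any continuous invariant subbundle $F$ of $TM_0$ satisfies
$$F=(F\cap E^s)\oplus(F\cap E^u),$$
and the summands have constant rank. Indeed, the equality holds at periodic points, and both ranks are upper semicontinuous. Applying this to $\ker dD_j$ and $\ker dD_{j+1}$, we split $Q$ into a uniformly contracted and a uniformly expanded subbundle. At a periodic point, the return map on $Q$ is a similarity of $V_j$, so one of the two is zero. After replacing $\lambda$ by $\lambda^{-1}$ if necessary, $\lambda$ contracts $Q$ uniformly.

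By compactness of $M_0$, there is $\epsilon>0$ such that the trajectory of $v^{B_0}$ from $x$ is defined up to time one whenever $|\bar v(x)|\leq\epsilon$. For large $k$, we have $|d\lambda^k(\bar v(x))|\leq\epsilon$ for all $(x,v)\in K\times C$. The complement $B=\lambda^{-k}_*B_0$ then satisfies $(*)$, because $\lambda^k$ sends $v^B$ to $(\rho(\lambda^k)v)^{B_0}$.

Property $(*)$ shows that the image of $D_{j+1}$ is $V_j$-invariant, so $D_{j+1}$ is surjective. Let $x_0,x_1$ lie in one fiber of $D_{j+1}$, and join them by a path $x_s$ in a fiber of $D_j$. Let $v_s\in V_j$ be the translation sending $D_{j+1}(x_s)$ to $D_{j+1}(x_0)$. It is continuous in $s$, and $v_0=v_1=0$. Take $B$ as in $(*)$ for these two paths, and move each $x_s$ by the time-one map of $v_s^B$. The result is a path from $x_0$ to $x_1$ in a fiber of $D_{j+1}$. The induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classification}]
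Identify $\widetilde M$ with $X$, and $\Lambda$ with $\rho(\Lambda)$. The group $\Gamma_1=\Gamma\cap N$ acts properly discontinuously on $X$, so it is discrete. It contains $[\Lambda_0,\Lambda_0]$, which is Zariski dense in $N$. A discrete Zariski dense subgroup of a unipotent group is a cocompact lattice~\cite[Chapter II]{Ra}. It follows that $N$ acts properly on $X$. Its stabilizers are compact and unipotent, hence trivial.

Thus $N$ acts simply transitively on $\widetilde M$. The group $\Lambda$ normalizes this action, so it acts on $\widetilde M\cong N$ by affine maps. The lattice $\Gamma_1$ has finite index in $\Gamma$, because $\Gamma_1\backslash\widetilde M$ is compact. Therefore $M$ is an infranilmanifold and $f$ is affine. A lift of a power of $f$ has a hyperbolic fixed point, so its linear part is hyperbolic, and $f$ is Anosov.
\end{proof}

\section{No quasihomogeneous structures with reductive isotropy or semisimple Killing algebra}\label{section5}

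In this section $M$ is closed and $\phi$ contains a volume. We use this volume to define $\sigma(x)\in\Lambda^n\lieg_x^*$, after a local choice of orientation. Let $\varphi_Z^t$ denote the local flow of a Killing field $Z$. Since $m=0$, equation (\ref{ode}) and the definition of the Lie bracket give
\begin{equation}\label{flow}
\sigma(\varphi^t_Z(x))=e^{-tZ}\cdot\sigma(x),\qquad(\varphi_Z^t)_*W=e^{-t\ad Z}\,W .
\end{equation}

\subsection{Reductive isotropy}

We prove Theorem~\ref{reductive}~(i). An ergodic group has a dense orbit, so by Gromov's theorem $\Omega$ is dense and is a single orbit of local isometries. Fix $x\in\Omega$ and write $\lieg,\liei,I$ for $\lieg_x,\liei_x,I_x$. Let $\delta(Z)=\tr\ad Z$.

\begin{lemma}\label{unimodular}
The Lie algebra $\lieg$ is unimodular.
\end{lemma}

\begin{proof}
Suppose not. The form $\delta$ is $I$-invariant and $I$ is reductive, so there is an $I$-invariant $Y\in\lieg$ with $\delta(Y)=1$. Transporting $Y(x)$ by local isometries gives a vector field $\xi$ on $\Omega$, invariant by all of them.

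Since $\xi$ commutes with $\lieg$, the derivative of $\sigma$ along $\xi$ is $(\dv\xi)\,\sigma$. At $x$ this derivative equals $-Y\cdot\sigma(x)$, by (\ref{flow}). Now $Y$ centralizes $\liei$, and $\sigma(x)$ is a volume form on $\lieg/\liei$. So $-Y\cdot\sigma(x)=\delta(Y)\sigma(x)$, and $\dv\xi\equiv1$.

Let $T(y)\in(0,\infty]$ be the forward time of existence of the trajectory of $\xi$ from $y$. This function is measurable and invariant by automorphisms, so it equals a constant $T_0$ almost everywhere on $\Omega$. For $0<t<T_0$, the time-$t$ map of $\xi$ is defined almost everywhere on $\Omega$, is injective, and multiplies volume by $e^t$. This is impossible, as $\Omega$ has finite volume.
\end{proof}

The algebra $\liei$ acts faithfully on $\lieg$, because a central element of a transitive algebra which vanishes at a point is zero. The trace form is nondegenerate on the Lie algebra of a reductive linear algebraic group. So the Killing form of $\lieg$ is nondegenerate on $\liei$.

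Let $d=\dim\liei$. By Lemma~\ref{unimodular}, the $\lieg$-modules $\Lambda^n\lieg^*$ and $\Lambda^d\lieg$ are isomorphic, and $\sigma(x)$ corresponds to a generator of $\Lambda^d\liei$. The Killing form thus induces an invariant quadratic form on $\Lambda^n\lieg^*$ which is nonzero on $\sigma(x)$. By (\ref{ode}), its value on $\sigma_t$ is constant along any path in $\Omega$ starting at $x$. Hence $\sigma_1\neq0$, and Proposition~\ref{criterion} gives $\Omega=M$.

\subsection{Semisimple Killing algebra}

We prove Theorem~\ref{reductive}~(ii). The statement is in the spirit of the theorem of Goldman and Hirsch on the holonomy of closed affine manifolds with parallel volume~\cite{GH}. If the orbit of $\sigma$ accumulates on zero, we will construct maps of degree one whose Jacobians are too small.

By analyticity, the local Killing fields extend to $\widetilde M$~\cite{Am,Gr}. They form a flat bundle $E\to M$ with fiber a semisimple algebra $\lieg$. After passing to a finite cover, $M$ is oriented and the monodromy lies in $G=\Int(\lieg)$. Then $\sigma$ is an analytic section of $\Lambda^nE^*$, and its zero set is $S=M\setminus\Omega$.

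Assume that $S$ is not empty, and let $\Omega_0$ be a component of $\Omega$. By (\ref{flow}), the values of $\sigma$ on $\Omega_0$ lie in one orbit $Gv\subset\Lambda^n\lieg^*$. The closure of this orbit contains $0$, since $\Omega_0$ has a boundary point in $S$.

We use Kempf's theorem over $\RR$~\cite[Corollary 3.5 and Theorem 4.2]{Ke}. It provides an $\RR$-diagonalizable element $Y\in\lieg$ with two properties: \emph{the vector $v$ is a sum of eigenvectors of $Y$ with positive eigenvalues, and the stabilizer of $v$ lies in the parabolic subgroup $P$ defined by $Y$}. Here $P$ is the product of the centralizer of $Y$ and of $\exp\lieu$, where $\lieu$ is the sum of the positive eigenspaces of $\ad Y$.

The affine subspace $\Delta_v=Y+\lieu$ is $P$-invariant, and $\exp\lieu$ acts simply transitively on it. So $\Delta_{gv}=g\Delta_v$ is well defined for $g\in G$. These affine subspaces form a compact family, as $G/P$ is compact. Choose an analytic Euclidean metric on $E$. For $x\in\Omega_0$, let $Y_x\in E_x$ be the point of $\Delta_{\sigma(x)}$ closest to the origin. The section $x\mapsto Y_x$ is analytic and bounded. It is a semialgebraic function of $\sigma(x)$ and of the metric at $x$, so its graph is subanalytic in $E$. There is then $\epsilon>0$ such that
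$$F_t(x)=\varphi^t_{Y_x}(x)$$
defines a map $F_t:\Omega_0\to\Omega_0$ for $|t|\leq\epsilon$, with subanalytic graph in $M\times M$. Let $J_t$ be its Jacobian.

\begin{lemma}\label{degree}
The function $J_t$ is integrable, and $\int_{\Omega_0}J_t=\vol(\Omega_0)$.
\end{lemma}

\begin{proof}
Killing flows preserve $S$, and the $Y_x$ are bounded. So if $x_j$ tends to a point of $S$, then $F_{t_j}(x_j)$ accumulates only on $S$, for any $|t_j|\leq\epsilon$. Thus $F_t$ is properly homotopic to the identity of $\Omega_0$, and has degree one. Its fibers over regular values are finite. Their cardinality is uniformly bounded, because the graph is subanalytic and relatively compact~\cite[Theorem 3.14]{BM}. The area formula shows first that $|J_t|$ is integrable, and then that $\int J_t=\deg(F_t)\vol(\Omega_0)$.
\end{proof}

\begin{lemma}\label{jacobian}
There are a finite set $\mathcal A$ of positive numbers and functions $c_a$ on $\Omega_0$ such that $J_t=\sum_{a\in\mathcal A}e^{-at}c_a$.
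\end{lemma}

\begin{proof}
Fix $x$. We now write $Y=Y_x$, and $\Delta_{\sigma(x)}=Y+\lieu$. Let $Z\in\lieg$ and $x_s=\varphi^s_Z(x)$. By (\ref{flow}), $\Delta_{\sigma(x_s)}=(\varphi_Z^s)_*\Delta_{\sigma(x)}$. So there is a smooth path $w_s$ in $\lieu$, with $w_0=0$, such that $Y_{x_s}=(\varphi_Z^s\circ\varphi^1_{w_s})_*Y$. It follows that
$$F_t(x_s)=\varphi_Z^s\circ\varphi^1_{w_s}\circ\varphi^t_Y\circ\varphi^{-1}_{w_s}(x).$$
Differentiate at $s=0$, and put $W=\dot w_0\in\lieu$. We find that $dF_t(Z(x))$ is the value at $F_t(x)$ of the Killing field $Z+W-e^{-t\ad Y}W$.

Choose $Z_1,\dots,Z_n$ with $\sigma(x)(Z_1,\dots,Z_n)=1$, and let $W_1,\dots,W_n$ be the corresponding elements of $\lieu$. Then
$$J_t(x)=\big(e^{-tY}\cdot\sigma(x)\big)\big(Z_1+W_1-e^{-t\ad Y}W_1,\ \dots,\ Z_n+W_n-e^{-t\ad Y}W_n\big).$$
Both $\sigma(x)$ and the $W_i$ are sums of eigenvectors of $Y$ with positive eigenvalues. So only exponentials $e^{-at}$ with $a>0$ occur. The possible values of $a$ form a finite set independent of $x$, because all the $Y_x$ are conjugate.
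\end{proof}

Each $c_a$ is a linear combination, with constant coefficients, of finitely many functions $J_t$. It is therefore integrable. The two lemmas give
$$\vol(\Omega_0)=\sum_{a\in\mathcal A}e^{-at}\int_{\Omega_0}c_a\qquad\mbox{for }|t|\leq\epsilon .$$
The functions $1$ and $e^{-at}$, $a\in\mathcal A$, are linearly independent, so $\vol(\Omega_0)=0$. This contradiction shows that $S$ is empty, and ends the proof of Theorem~\ref{reductive}.

\end{document}
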